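\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}^2}
\def\H{\mathcal{H}}
\def\LL{\mathcal{L}}
\def\QQ{\mathcal{Q}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\inte}{int}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[The generalized Cheeger problem in 3d convex sets]{On the generalized Cheeger problem in 3d convex sets\\ and an application to boxes and waveguides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the sets which minimize the ratio between perimeter and a power of the volume inside a bounded convex set $\Omega\subseteq\R^3$. We prove that they are always convex, and we describe them through Minkowski's problem. This follows from a result on the subsets of $\Omega$ of least perimeter and prescribed volume: for every volume they are convex and unique up to translations, which answers in dimension three a question of Stredulinsky and Ziemer. Generalized Cheeger sets turn out to be unique up to translations for all but countably many exponents, and for every exponent if $\Omega$ is symmetric. The structure theorem of Pratelli and Saracco for rectangles is then extended to boxes and straight waveguides.
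\end{abstract}

\maketitle

\section*{Introduction}

Given an open set $\Omega\subseteq\R^n$ and an exponent $1<\alpha<n/(n-1)$, the $\alpha$-Cheeger problem is
\begin{equation}\label{pb}
h_\alpha(\Omega):=\inf_{E\subseteq\Omega}\frac{P(E)}{|E|^{1/\alpha}}\,,
\end{equation}
where $P(E)$ is the perimeter and $|E|$ the volume. Its solutions are the \emph{$\alpha$-Cheeger sets}, and $\alpha=1$ gives the classical Cheeger problem. Each solution is an \emph{isoperimetric set} of $\Omega$, that is, no subset of $\Omega$ with the same volume has smaller perimeter.

Pratelli and Saracco~\cite{PS} proved that $\alpha$-Cheeger sets exist when $|\Omega|<\infty$, and that they are convex when $\Omega$ is convex and planar. They also determined them for rectangles and strips. In a long rectangle, for instance, they are the translates of a single stadium. The planar theory was later extended to Jordan domains without necks by Leonardi and Saracco~\cite{LS} and by Caroccia and Saracco~\cite{CS}. The latter authors showed that $\alpha$ determines the volume of the $\alpha$-Cheeger sets, and suggested that their result should have an analogue for convex sets in higher dimension.

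For $n\geq3$, even convexity was open. The question whether the isoperimetric sets of a convex set are convex goes back to Stredulinsky and Ziemer~\cite{SZ}, who gave a positive answer when the largest ball in $\Omega$ touches $\partial\Omega$ along a great circle. Rosales~\cite{Ros} settled the case of rotational symmetry. By the work of Alter, Caselles and Chambolle~\cite{ACC,AC}, the answer is also positive for volumes not smaller than that of the Cheeger set. However, the volume of an $\alpha$-Cheeger set never exceeds this threshold. The same threshold appears in the recent work~\cite{BDG} on Almgren's related problem of drops in a convex potential. To our knowledge, the general question has remained open in every dimension $n\ge3$.

In this paper we solve it for $n=3$, with no assumption on the bounded convex set $\Omega$ or on the volume. We prove (Theorem~\ref{iso}) that \emph{the isoperimetric sets of any given volume are convex, of class ${\rm C}^{1,1}$, and translates of one another}. They have the form $C+B_r$, where the convex body $C$ has the area measure of the ball $B_r$, plus a positive measure carried by the directions in which the set touches $\partial\Omega$. We deduce (Theorem~\ref{cheeger}) that \emph{all $\alpha$-Cheeger sets are convex and of this form}. They are unique up to translations for all but countably many $\alpha$, and for every $\alpha$ if $\Omega$ is symmetric. Dimensions $n\geq4$ and curved waveguides are not treated here.

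The idea is to replace the constraint $E\subseteq\Omega$ by a penalization which is linear in the support function of $E$, and to prove a sharp inequality for the penalized functional among \emph{all} sets. The proof depends on Topping's recent estimate of the mean width by the total mean curvature~\cite{Top}. It also uses the two-point function of De Philippis and Goldman~\cite{DG}. The bodies $C+B_r$ themselves are not new. For atomic measures they were used by Alarc\'on and Souam~\cite{AS1,AS2} to construct capillary surfaces, and the condition on $C$ is the optimality condition for Urysohn's problem in a container, see Kutateladze~\cite{Kut}. What is new is their minimality for the perimeter.

Section~\ref{prel} collects the tools we need, and Section~\ref{ineq} contains the sharp inequality. Isoperimetric sets are studied in Section~\ref{secis} and $\alpha$-Cheeger sets in Section~\ref{secch}. In Section~\ref{boxes} we apply the results to boxes and straight waveguides.

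\section{Preliminary properties\label{prel}}

Here we fix the notation, recall some known results, and introduce the penalized functional.

Unless otherwise stated, sets are bounded subsets of $\R^3$ with finite perimeter and positive volume, identified up to null sets. We write $\co(E)$ for the smallest closed convex set containing almost all of $E$, and $h_E$ for its support function, which is $1$-homogeneous on $\R^3$. The closed ball of radius $r$ centered at the origin is $B_r$, and $B=B_1$. The area measure of $\Sp$ is $\sigma$, and the surface area measure of a compact convex set $C$ is $S_C$. The mean curvature is the \emph{sum} of the principal curvatures with respect to the outer normal $\nu$.

A finite nonnegative measure $\mu$ on $\Sp$ is \emph{balanced} if $\int u\,d\mu(u)=0$. For such a measure we set
\[
W_\mu(E)=\int_{\Sp}h_E\,d\mu\,,\qquad M(E)=W_\sigma(E)\,.
\]
The functional $W_\mu$ is nonnegative, monotone, and invariant under translations. The quantity $M(E)$ is $2\pi$ times the mean width, and $M(E)\geq\pi\operatorname{diam}\co(E)$. The following facts can be found in~\cite{Sch}.

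\begin{thm}\label{classical}
Let $C$ and $K$ be convex bodies in $\R^3$.
\begin{itemize}
\item[{\bf 1.}] One has $3|C|=\int h_C\,dS_C$ and $P(C)=S_C(\Sp)$. Moreover, $|C+B|=|C|+P(C)+M(C)+4\pi/3$ and $P(C+B)=P(C)+2M(C)+4\pi$.
\item[{\bf 2.}] One has $\int h_K\,dS_C\geq3|K|^{1/3}|C|^{2/3}$, with equality only if $K$ and $C$ are homothetic.
\item[{\bf 3.}] For every balanced $\mu$ there is a unique convex body $C_\mu$ with centroid at the origin and $S_{C_\mu}=\sigma+\mu$.
\end{itemize}
\end{thm}

The body $C_\mu$ depends continuously on $\mu$ in the weak* topology. Indeed, $M(C_\mu)\leq3|C_\mu|\leq P(C_\mu)^{3/2}$ bounds its diameter, so the claim follows from Blaschke's selection theorem, the weak continuity of area measures, and uniqueness.

\begin{thm}[Topping~{\cite[Theorem~1.4]{Top}}]\label{topping}
Let $\Gamma\subseteq\R^3$ be a closed, connected, embedded smooth surface, with mean curvature $H$ and convex hull $K$. Then $\int_\Gamma H_+\,d\H^2\geq2M(K)$.
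\end{thm}

By smooth approximation, the inequality extends to embedded ${\rm C}^1$ surfaces of class $W^{2,p}$, $p>2$. We will only use it when $H\geq0$, a case also covered by Miura~\cite{Miu}. The next result is needed only for the uniqueness statements in symmetric domains.

\begin{thm}[Logarithmic Minkowski inequality]\label{logM}
Let $G$ be either the group generated by the reflections in three planes which meet only at the origin, or the group $\{\pm{\rm Id}\}$. If the convex bodies $C$ and $K$ are $G$-invariant, then
\begin{equation}\label{LM}
\int_{\Sp}h_C\log\frac{h_K}{h_C}\,dS_C\geq|C|\log\frac{|K|}{|C|}\,.
\end{equation}
\end{thm}

The first case is due to B\"or\"oczky and Kalantzopoulos~\cite{BK}, after Saroglou~\cite{Sar}. The second is equivalent, by~\cite{BLYZ}, to the logarithmic Brunn--Minkowski inequality, which is proved in the preprint~\cite{OAI}. We call $\Omega$ \emph{symmetric} if a translate of $\Omega$ is invariant under one of these groups.

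\begin{lem}\label{compare}
If $K$ and $C$ are convex bodies with $S_K\geq S_C$, then $\int h_K\,dS_C\geq3|C|$, with equality only if $K$ is a translate of $C$.
\end{lem}
\begin{proof}
We can assume $0\in K$. Then $3|K|\geq\int h_K\,dS_C\geq3|K|^{1/3}|C|^{2/3}$. This gives $|K|\geq|C|$, and hence the inequality. In case of equality, the two bodies are homothetic and have the same volume.
\end{proof}

We now define the penalized functional. For a balanced $\mu$, let
\[
\Psi_\mu(E)=\max_{\lambda>0}\Big\{\lambda^2P(E)+\lambda W_\mu(E)-\lambda^3|E|\Big\}\,,
\]
which is invariant under translations and dilations of $E$. The function in braces has exactly one positive critical point. We call $E$ \emph{normalized} if this point is $\lambda=1$. In that case
\begin{equation}\label{norm}
3|E|=2P(E)+W_\mu(E)\,,\qquad3\Psi_\mu(E)=P(E)+2W_\mu(E)\,.
\end{equation}
Let $E_\mu=C_\mu+B$ and $m=\mu(\Sp)$. Theorem~\ref{classical} gives $3|C_\mu|=M(C_\mu)+W_\mu(C_\mu)$, as well as
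\begin{gather*}
P(E_\mu)=8\pi+m+2M(C_\mu)\,,\qquad W_\mu(E_\mu)=W_\mu(C_\mu)+m\,,\\
|E_\mu|=|C_\mu|+M(C_\mu)+m+\tfrac{16}3\pi\,.
\end{gather*}
Therefore $E_\mu$ is normalized, and
\begin{equation}\label{J}
\Psi_\mu(E_\mu)=J(\mu):=2|C_\mu|+\mu(\Sp)+\tfrac83\pi\,.
\end{equation}

\section{A sharp inequality for the penalized functional\label{ineq}}

The goal of this section is to prove that $E_\mu$ minimizes $\Psi_\mu$. We first study the regularity, the convex hull and the connectedness of a class of sets which contains all possible minimizers. Then we apply Theorem~\ref{topping}.

\subsection{Sets which are minimal in their convex hull}

\begin{defin}
A set $E$ is \emph{hull-minimal} if there is a ${\rm C}^1$ function $g$, defined near $|E|$, such that $g(|E|)=P(E)$, $g'(|E|)=1$, and $P(F)\geq g(|F|)$ for every $F\subseteq\co(E)$ with $|F|$ close to $|E|$.
\end{defin}

Throughout this subsection $E$ is hull-minimal and $K=\co(E)$.

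\begin{lem}\label{reg}
The set $E$ can be taken open, with $\partial E$ a compact embedded surface of class ${\rm C}^1$ and $W^{2,p}$ for all $p<\infty$. Its mean curvature satisfies $0\leq H_E\leq1$ almost everywhere. The part $\Sigma=\partial E\setminus\partial K$ is analytic with $H_E=1$. If $A$ is its shape operator, then
\begin{equation}\label{stab}
\QQ(\varphi):=\int_\Sigma\big(|\nabla\varphi|^2-|A|^2\varphi^2\big)\geq0\qquad\text{for all $\varphi\in{\rm C}^\infty_c(\Sigma)$ with $\int_\Sigma\varphi=0$.}
\end{equation}
\end{lem}
\begin{proof}
Intersecting with a convex set does not increase the perimeter. Hence there is $\Lambda$ such that
\[
P(F)\geq P(F\cap K)\geq g(|F\cap K|)\geq P(E)-\Lambda|E\Delta F|
\]
whenever $E\Delta F$ lies in a sufficiently small ball. So $E$ is a $(\Lambda,r_0)$-minimizer of the perimeter in $\R^3$. Its boundary is then a ${\rm C}^{1,\gamma}$ surface with bounded distributional mean curvature~\cite[Part~III]{Mag}, and elliptic regularity gives $W^{2,p}$.

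Inward variations are admissible everywhere, so $H_E\leq g'(|E|)=1$. On $\Sigma$ all variations are admissible, so $H_E=1$ there and $\Sigma$ is analytic. At points of $\partial E\cap\partial K$ the surface lies on one side of its tangent plane, so $H_E\geq0$ almost everywhere on this set. Finally, $E$ minimizes the perimeter among the subsets of $K$ with the same volume, and~\eqref{stab} is the usual stability inequality~\cite{BdC}.
\end{proof}

Let $\mu_E$ be the image under $\nu$ of the nonnegative measure $(1-H_E)\,d\H^2$ on $\partial E$. By Alexandrov's theorem, $h_K$ is twice differentiable at $\sigma$-almost every $u\in\Sp$. We denote by $R(u)\geq0$ its Hessian restricted to $u^\perp$.

\begin{lem}\label{hull}
For $\sigma$-almost every $u$ one has $R(u)>0$ and $\tr R(u)^{-1}\leq1$. Moreover, $K=K'+B$ for a convex body $K'$ such that $S_{K'}\geq\sigma+\mu_E$, with equality if $E=K$.
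\end{lem}
\begin{proof}
Let $h_K$ be twice differentiable at $u$. The point $\nabla h_K(u)$ is exposed in $K$, so it belongs to $\partial E$. Choose coordinates in which this point is the origin and $u=e_3$, and write $\partial E$ locally as the graph of a function $w$. Fix $\delta>0$. For small $\xi,y\in\R^2$,
\[
\xi\cdot y+w(y)\leq h_K(\xi,1)\leq\tfrac12(R(u)+\delta I)\xi\cdot\xi\,.
\]
Choosing $\xi=(R(u)+\delta I)^{-1}y$, we find $w(y)\leq-\frac12(R(u)+\delta I)^{-1}y\cdot y$, with equality at $y=0$. Since $w\in W^{2,p}$ and $H_E\leq1$, Bony's maximum principle~\cite{Bon} gives $\tr(R(u)+\delta I)^{-1}\leq1$. The first claim follows as $\delta\to0$.

In particular, $R(u)\geq I$. The singular part of the distributional Hessian of $h_K$ is nonnegative, so $h_K(x)-|x|$ is convex. It is thus the support function of a compact convex set $K'$, and $K=K'+B$. Consequently $\partial K$ is ${\rm C}^{1,1}$, with principal curvatures $\kappa_1,\kappa_2\in[0,1]$.

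For $s\geq0$, the measure $S_{K+sB}$ is the image under $\nu_K$ of $(1+s\kappa_1)(1+s\kappa_2)\,d\H^2$. On the other hand, $S_{K'+(1+s)B}$ is a quadratic polynomial in $s\in[-1,\infty)$ with leading coefficient $\sigma$. Evaluating at $s=-1$, we see that $S_{K'}-\sigma$ is the image under $\nu_K$ of $(1-H_K)\,d\H^2$.

On $\partial K\cap\partial E$ the two normals agree, and $H_K=H_E$ almost everywhere because both surfaces are $W^{2,p}$. A point of $\partial K\setminus\partial E$ is not extreme, so it lies inside a segment of $\partial K$. Hence $\kappa_1\kappa_2=0$ almost everywhere on this set, and $H_K\leq1$ there. Since $1-H_E$ vanishes on $\Sigma$, we obtain $S_{K'}-\sigma\geq\mu_E$, with equality if $E=K$. Finally, $S_{K'}\geq\sigma$ forces $K'$ to have interior points.
\end{proof}

The next proof uses the function $\zeta$ of De Philippis and Goldman~\cite{DG}. In a container, $\zeta$ can be a Jacobi field, as happens for two capsules in a cylinder, and this case needs an additional argument.

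\begin{lem}\label{conn}
The set $E$ is connected.
\end{lem}
\begin{proof}
Suppose it is not. By~\eqref{stab}, at most one component of $E$ carries on its boundary a function with $\QQ<0$. Hence there is a component $E_1$ such that $\QQ(\varphi)\geq0$ for all Lipschitz $\varphi$ with compact support in $\Sigma\cap\partial E_1$. This last set is not empty, since otherwise $E_1=\inte K$. Let $D$ be one of its components, and define
\[
\zeta(x)=h_K(\nu(x))-x\cdot\nu(x)\,,\qquad x\in\partial E\,.
\]
The function $\zeta$ is continuous, positive and locally Lipschitz on $\Sigma$, and zero on $\partial E\setminus\Sigma$. In particular it vanishes on $\overline D\setminus D$. Let $\LL=\Delta+|A|^2$.

\emph{Step I. One has $\LL\zeta=0$ on $D$.} Let $h$ be a smooth $1$-homogeneous function whose tangential Hessian $R_h$ is positive. Since $\tr A=1$ on $\Sigma$, we have $\Delta\nu=-|A|^2\nu$ and $\LL(x\cdot\nu)=1$. Thus
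\begin{equation}\label{jac}
\begin{split}
\LL\big(h(\nu)-x\cdot\nu\big)&=\tr(R_hA^2)-1\\
&=\tr\big((A-R_h^{-1})R_h(A-R_h^{-1})\big)+\big(1-\tr R_h^{-1}\big)\,.
\end{split}
\end{equation}
Take $h(x)=\int_{SO(3)}h_K(\Theta x)\,\eta(\Theta)\,d\Theta$, where $\eta$ is a smooth probability density. By Fatou's lemma applied to second differences, $R_h(u)\geq\int\Theta^TR(\Theta u)\Theta\,\eta(\Theta)\,d\Theta$. The map $R\mapsto\tr R^{-1}$ is convex and decreasing, so Lemma~\ref{hull} gives $\tr R_h^{-1}\leq1$. Hence~\eqref{jac} is nonnegative. Letting $\eta$ concentrate at the identity, we find that $\LL\zeta$ is a nonnegative measure on $\Sigma$.

For $\eps>0$, the function $\varphi=(\zeta-\eps)_+$ has compact support in $D$, and
\[
0\leq\QQ(\varphi)=-\int_D\varphi\,d(\LL\zeta)+\eps\int_D|A|^2\varphi\,.
\]
Since $|A|\in L^2(\partial E)$, letting $\eps\to0$ gives $\LL\zeta=0$ on $D$. In particular, $\zeta$ is analytic on $D$.

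\emph{Step II. A translate of $D$ lies in $\partial K$.} If $\det A\equiv0$ on $D$, then $D$ is a piece of a round cylinder and $\zeta$ is constant along its rulings. This is impossible, since $\zeta$ is positive in $D$ and zero on $\overline D\setminus D$. By analyticity, $D^*=\{\det A\neq0\}$ is then open and dense in $D$.

Near $x\in D^*$ the map $\nu$ is a diffeomorphism and $h_K(\nu)=\zeta+x\cdot\nu$, so $h_K$ is smooth near $\nu(x)$. We can then use~\eqref{jac} with $h=h_K$, and Step~I gives $RA=I$. Therefore $Z(x)=\nabla h_K(\nu(x))-x$ is locally constant on $D^*$, and $\zeta=Z\cdot\nu$. By analyticity, there is $z\neq0$ such that $\zeta=z\cdot\nu$ on all of $D$. Since $\nu$ is an open map on $D^*$, we get $Z\equiv z$. So, for $x\in D^*$, the point $x+z$ is an exposed point of $K$ with normal $\nu(x)$, and thus it lies in $\overline E$. By continuity,
\begin{equation}\label{shift}
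x+z\in\overline E\cap\partial K\,,\qquad\nu_K(x+z)=\nu(x)\qquad\text{for all }x\in D\,.
\end{equation}

\emph{Step III. Sliding $E_1$.} Regard $z$ as the upward direction, and let $\Gamma=\{y\in\partial K:\nu_K(y)\cdot z>0\}$. This is the upper boundary of $K$, a graph over the interior of the projection of $K$, so it is connected. By~\eqref{shift}, $D+z$ is an open subset of $\Gamma$. It is also closed in $\Gamma$: if $x\in\overline D$ and $x+z\in\Gamma$, then $\zeta(x)>0$ and so $x\in D$. Hence $D=\Gamma-z$, and this graph divides $\inte K$ into two parts. The connected set $E_1$ lies in the lower one, because $\nu\cdot z>0$ on $D$. It follows that $E_1+tz\subseteq K$ for all $t\in[0,1]$.

For $x\in D$ we have $x+2z\notin K$, hence $x+z\notin\overline{E_1}$. By~\eqref{shift}, $\overline{E_1}+z$ then meets $\overline E\setminus\overline{E_1}$. Let $t\in(0,1]$ be the first time at which $\overline{E_1}+tz$ meets $\overline E\setminus\overline{E_1}$, and let $F=(E\setminus E_1)\cup(E_1+tz)$. Then $F\subseteq K$, $|F|=|E|$ and $P(F)\leq P(E)$. So $P(F)=P(E)$, and $F$ is hull-minimal with the same $g$. The perimeter measure of $F$ is therefore the sum of those of its two pieces, and it has density $2$ at a contact point. This contradicts Lemma~\ref{reg}.
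\end{proof}

\subsection{The inequality}

\begin{thm}\label{key}
For every balanced measure $\mu$ and every set $E\subseteq\R^3$, one has $\Psi_\mu(E)\geq J(\mu)$. Equality holds if and only if $E$ is homothetic to $E_\mu$.
\end{thm}
\begin{proof}
\emph{Step I. A normalized minimizer $E$ of $\Psi_\mu$ is hull-minimal, and $\mu_E=\mu$.} Write $\Psi_\mu(F)=\psi(P(F),W_\mu(F),|F|)$. The function $\psi$ is smooth and increasing in its first two variables. Its gradient at the point corresponding to $E$ is $(1,1,-1)$. Define $g$ near $|E|$ by $\psi(g(v),W_\mu(E),v)=\Psi_\mu(E)$, so that $g(|E|)=P(E)$ and $g'(|E|)=1$. If $F\subseteq\co(E)$, then $W_\mu(F)\leq W_\mu(E)$, and minimality gives $P(F)\geq g(|F|)$. Hence $E$ is hull-minimal.

Now let $X$ be a smooth vector field and $E^\eps=({\rm Id}+\eps X)(E)$. As $\eps\searrow0$, the quotients $(h_{E^\eps}(u)-h_E(u))/\eps$ converge boundedly to
\[
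d_X(u)=\max\big\{X(x)\cdot u:\ x\in\overline E,\ x\cdot u=h_E(u)\big\}\,,
\]
and $\nu(x)=u$ at all the points $x$ involved. By minimality,
\[
\int_{\partial E}(H_E-1)\,X\cdot\nu+\int_{\Sp}d_X\,d\mu\geq0\,.
\]
Given $f\in{\rm C}(\Sp)$, let $X$ converge to $f(\nu)\nu$ uniformly on $\partial E$. We obtain $\int f\,d\mu\geq\int f\,d\mu_E$. Since $f$ is arbitrary, $\mu_E=\mu$.

\emph{Step II. A normalized minimizer $E$ is a translate of $E_\mu$.} Let $m=\mu(\Sp)$, and let $K=\co(E)=K'+B$ as in Lemma~\ref{hull}. By Step~I,
\[
P(E)=m+\int_{\partial E}H_E\,,\qquad S_{K'}\geq\sigma+\mu=S_{C_\mu}\,.
\]
Since $E$ is connected, its outer boundary is a connected surface whose convex hull is $K$. As $H_E\geq0$ on $\partial E$, Theorem~\ref{topping} yields $P(E)\geq m+2M(K)$. Using~\eqref{norm} and Lemma~\ref{compare}, we find
\begin{align*}
3\Psi_\mu(E)=P(E)+2W_\mu(K)&\geq m+2\int h_K\,d(\sigma+\mu)\\
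&=8\pi+3m+2\int h_{K'}\,dS_{C_\mu}\geq8\pi+3m+6|C_\mu|=3J(\mu)\,.
\end{align*}
But $\Psi_\mu(E)\leq J(\mu)$ by~\eqref{J}, so equality holds throughout, and $K$ is a translate of $E_\mu$. In particular $W_\mu(E)=W_\mu(E_\mu)$. Then~\eqref{norm} gives first $P(E)=P(E_\mu)$, and then $|E|=|E_\mu|=|K|$. Thus $E=K$.

\emph{Step III. Conclusion.} Assume first that $\mu\geq\eps\sigma$ for some $\eps>0$, and take a normalized minimizing sequence $E_k$. By~\eqref{norm}, $P(E_k)$ and $W_\mu(E_k)\geq\eps M(E_k)$ are bounded. After translations, the sets therefore lie in a fixed ball. The inequality $3|E_k|\geq2P(E_k)$ and the isoperimetric inequality bound $|E_k|$ from below. So a subsequence converges in $L^1$ to a set $E$ of positive volume.

We have $P(E)\leq\liminf P(E_k)$ and $h_E\leq\liminf h_{E_k}$. By Fatou's lemma, $E$ is a minimizer, and by Step~II the minimum is $J(\mu)$.

For a general $\mu$ and any set $E$, let $\eps\to0$ in $\Psi_{\mu+\eps\sigma}(E)\geq J(\mu+\eps\sigma)$. This proves the inequality. A set attaining equality is a minimizer, so Step~II applies to it.
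\end{proof}

\section{Isoperimetric sets for convex sets\label{secis}}

In this section and the next one, $\Omega\subseteq\R^3$ is open, bounded and convex. We show that $\mu$ can be chosen so that a rescaled copy of $E_\mu$ solves the isoperimetric problem in $\Omega$.

\begin{defin}
A convex body $E\subseteq\overline\Omega$ is \emph{in equilibrium in $\Omega$ with radius $r>0$} if
\begin{equation}\label{equil}
E=C+B_r\,,\qquad S_C=r^2(\sigma+\mu)\,,
\end{equation}
where $\mu$ is a balanced measure concentrated on $\{u\in\Sp:h_E(u)=h_\Omega(u)\}$.
\end{defin}

Equivalently, $E$ is a translate of $rE_\mu$ contained in $\overline\Omega$, and $W_\mu(E)=W_\mu(\Omega)$. Any other translate of $E$ contained in $\overline\Omega$ is then in equilibrium too.

\begin{lem}\label{exist}
For every $v\in(0,|\Omega|)$ there is a body of volume $v$ in equilibrium in $\Omega$.
\end{lem}
\begin{proof}
Assume that $B_\rho\subseteq\Omega$, so that $\rho\,\mu(\Sp)\leq W_\mu(\Omega)$. For $N>0$, the set $X_N$ of balanced measures with $W_\mu(\Omega)\leq N$ is convex and weak* compact. Let $r_\mu=(v/|E_\mu|)^{1/3}$ and $F_\mu=r_\mu E_\mu$, and set
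\[
f(\mu,\eta)=\int(h_{F_\mu}-h_\Omega)\,d(\eta-\mu)\,.
\]
This function is continuous in $\mu$, affine in $\eta$, and zero on the diagonal. By Ky Fan's minimax inequality~\cite{Fan}, there is $\mu\in X_N$ such that $f(\mu,\eta)\leq0$ for all $\eta\in X_N$.

The choice $\eta=0$ gives $W_\mu(\Omega)\leq W_\mu(F_\mu)$. With $m=\mu(\Sp)$, we have $|E_\mu|\geq\max\{|C_\mu|,m\}$ and $W_\mu(E_\mu)\leq3|C_\mu|+m$. Hence, by point~2 of Theorem~\ref{classical},
\begin{align*}
W_\mu(\Omega)&\leq3v^{1/3}|C_\mu|^{2/3}+v^{1/3}m^{2/3}\\
&\leq\Big(\frac v{|\Omega|}\Big)^{1/3}\big(M(\Omega)+W_\mu(\Omega)\big)+v^{1/3}\Big(\frac{W_\mu(\Omega)}\rho\Big)^{2/3}.
\end{align*}
Since $v<|\Omega|$, this bounds $W_\mu(\Omega)$ independently of $N$. So $W_\mu(\Omega)<N$ if $N$ is large. We can then take $\eta=\mu+\eps\eta'$, with $\eta'$ balanced and $\eps$ small, and we obtain
\begin{equation}\label{allW}
W_{\eta'}(F_\mu)\leq W_{\eta'}(\Omega)\qquad\text{for every balanced }\eta'\,.
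\end{equation}
In particular, $W_\mu(F_\mu)=W_\mu(\Omega)$.

It remains to translate $F_\mu$ into $\overline\Omega$. Let $z\in\R^3$ minimize $\max_{u\in\Sp}(h_{F_\mu}(u)+z\cdot u-h_\Omega(u))$. By minimality, the origin lies in the convex hull of the directions attaining the maximum. These directions thus carry a balanced probability measure $\eta'$. The maximum equals $W_{\eta'}(F_\mu)-W_{\eta'}(\Omega)$, which is nonpositive by~\eqref{allW}. So $F_\mu+z\subseteq\overline\Omega$.
\end{proof}

\begin{thm}[Structure theorem of isoperimetric sets for convex sets]\label{iso}
Let $\Omega\subseteq\R^3$ be open, bounded and convex, and let $0<v<|\Omega|$. There is a body $E=C+B_r$ of volume $v$ in equilibrium in $\Omega$, and for any such body the following hold:
\begin{itemize}
\item[(i)] the isoperimetric sets of $\Omega$ with volume $v$ are exactly the translates of $E$ contained in $\overline\Omega$; in particular, they are convex and of class ${\rm C}^{1,1}$;
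\item[(ii)] the free boundary $\partial E\cap\Omega$ has constant mean curvature $1/r$;
\item[(iii)] $C$ has the largest volume among the convex bodies $\widetilde C$ such that $\widetilde C+B_r\subseteq\overline\Omega$ and $M(\widetilde C)\leq M(C)$.
\end{itemize}
\end{thm}
\begin{proof}
Existence is Lemma~\ref{exist}. By scaling, we can assume $r=1$.

Let $F\subseteq\Omega$ satisfy $|F|=v$ and $P(F)\leq P(E)$. Since $W_\mu(F)\leq W_\mu(\Omega)=W_\mu(E)$, we have $\Psi_\mu(F)\leq\Psi_\mu(E)=J(\mu)$. By Theorem~\ref{key}, $F$ is homothetic to $E$. As the volumes agree, it is a translate of $E$. This proves~(i).

By Step~I in the proof of Theorem~\ref{key}, $\mu_E=\mu$. At $x\in\partial E\cap\Omega$ we have $h_E(\nu(x))<h_\Omega(\nu(x))$, and these directions form a $\mu$-null set. Hence the nonnegative function $1-H_E$ vanishes almost everywhere on $\partial E\cap\Omega$, and~(ii) follows by elliptic regularity.

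Finally, if $\widetilde C$ is as in~(iii), then $W_\mu(\widetilde C)\leq W_\mu(\Omega)-\mu(\Sp)=W_\mu(C)$. Therefore
\[
3|\widetilde C|^{1/3}|C|^{2/3}\leq M(\widetilde C)+W_\mu(\widetilde C)\leq M(C)+W_\mu(C)=3|C|\,.\qedhere
\]
\end{proof}

\begin{rem}
The free boundary is not empty, because $v<|\Omega|$. So the volume determines $r$ by~(ii), and then it determines $\mu$ by~\eqref{equil}.
\end{rem}

\section{$\alpha$-Cheeger sets for convex sets\label{secch}}

We now return to~\eqref{pb}, where $1<\alpha<3/2$. After Theorem~\ref{iso}, it only remains to understand which volumes are selected by a given exponent.

\begin{lem}\label{necess}
Every $\alpha$-Cheeger set $E$ of $\Omega$ is in equilibrium with radius
\begin{equation}\label{radius}
r=\frac{\alpha|E|}{P(E)}\,.
\end{equation}
\end{lem}
\begin{proof}
If $|E|<|\Omega|$, then Theorem~\ref{iso} applies. A variation supported in the free boundary shows that its mean curvature is $P(E)/(\alpha|E|)$, which gives~\eqref{radius}.

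If $E=\Omega$, rescale so that $P(E)=\alpha|E|$. Then $E$ is hull-minimal with $g(v)=P(E)(v/|E|)^{1/\alpha}$, and Lemma~\ref{hull} gives~\eqref{equil} with $r=1$ and $\mu=\mu_E$.
\end{proof}

In a symmetric domain the converse is true as well. In the next lemma we also allow $\alpha\leq1$ in~\eqref{pb}.

\begin{lem}\label{suff}
Let $\Omega$ be symmetric, and let $E$ be in equilibrium with radius $r$ and measure $\mu$. Set $\alpha=rP(E)/|E|$. Then $\alpha\leq3/2$, with equality only if $\mu=0$. If $\alpha<3/2$, the $\alpha$-Cheeger sets of $\Omega$ are exactly the translates of $E$ contained in $\overline\Omega$.
\end{lem}
\begin{proof}
Assume that $r=1$ and that $\Omega$ is invariant under a group $G$ as in Theorem~\ref{logM}. Write $P=P(E)$, $W=W_\mu(E)$ and $m=\mu(\Sp)$. By~\eqref{norm}, $\alpha=3P/(2P+W)$, which gives the first claim. Now let $\alpha<3/2$, so that $m>0$, and define
\[
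\kappa=\frac W{J(\mu)}=\frac{3W}{P+2W}=\frac{3-2\alpha}{2-\alpha}\,.
\]
We claim that
\begin{equation}\label{logconv}
J(s\mu)>s^\kappa J(\mu)\qquad\text{for all }s>0,\ s\neq1\,.
\end{equation}

Each element of $G$ maps $E$ onto a translate of $E$. This follows from Theorem~\ref{iso}, and it is trivial if $E=\overline\Omega$. Hence $\mu$ is $G$-invariant, and so are $C=C_\mu$ and $K=C_{s\mu}$. Let $\theta\in[0,1]$ be the density of $\mu$ with respect to $S_C$. Then $S_K=(1-\theta+s\theta)S_C\geq s^\theta S_C$. We apply Jensen's inequality for the probability measure $h_C\,dS_C/(3|C|)$, and then~\eqref{LM}, to get
\[
\frac{|K|}{|C|}\geq\int\frac{h_K}{h_C}\,s^\theta\,\frac{h_C\,dS_C}{3|C|}\geq\Big(\frac{|K|}{|C|}\Big)^{1/3}s^{W_\mu(C)/(3|C|)}\,.
\]
That is, $|K|\geq|C|s^\gamma$ with $\gamma=W_\mu(C)/(2|C|)$. By~\eqref{J} and the weighted arithmetic--geometric mean inequality, which is strict because $s\neq1$ and $m>0$,
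\[
J(s\mu)\geq2|C|s^\gamma+ms+\tfrac83\pi>J(\mu)\,s^{(2|C|\gamma+m)/J(\mu)}\,.
\]
Since $2|C|\gamma+m=W$, this is~\eqref{logconv}.

Now let $F\subseteq\Omega$ have ratio not larger than that of $E$. Then $|F|=\tau^\alpha|E|$ and $P(F)\leq\tau P$ for some $\tau>0$. Put $\lambda=\tau^{1-\alpha}$ and $s=\tau^{2-\alpha}$, so that $s^\kappa=\tau^{3-2\alpha}$. Since $W_\mu(F)\leq W$, we have
\[
P(\lambda F)\leq s^\kappa P\,,\qquad W_{s\mu}(\lambda F)\leq s^\kappa W\,,\qquad|\lambda F|=s^\kappa|E|\,.
\]
Theorem~\ref{key} then gives $J(s\mu)\leq\Psi_{s\mu}(\lambda F)\leq s^\kappa J(\mu)$. By~\eqref{logconv} we must have $s=1$, that is, $\tau=1$. The equality case of Theorem~\ref{key} shows that $F$ is a translate of $E$.
\end{proof}

\begin{thm}[Structure theorem of $\alpha$-Cheeger sets for convex sets]\label{cheeger}
Let $\Omega\subseteq\R^3$ be open, bounded and convex. Then the following hold:
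\begin{itemize}
\item[(i)] for every $\alpha\in(1,3/2)$, every $\alpha$-Cheeger set is convex, of class ${\rm C}^{1,1}$, and in equilibrium with the radius~\eqref{radius}; two such sets with the same volume are translates of each other;
\item[(ii)] for all but countably many $\alpha\in(1,3/2)$, the $\alpha$-Cheeger set is unique up to translations;
\item[(iii)] if $\Omega$ is symmetric, then uniqueness up to translations holds for every $\alpha\in(1,3/2)$, and the $\alpha$-Cheeger sets are exactly the bodies in equilibrium which satisfy~\eqref{radius};
\item[(iv)] if $\Omega$ is symmetric, then every isoperimetric set whose volume lies strictly between that of a largest ball in $\Omega$ and that of the Cheeger set is an $\alpha$-Cheeger set for exactly one $\alpha\in(1,3/2)$.
\end{itemize}
\end{thm}
\begin{proof}
Recall that $\alpha$-Cheeger sets exist by~\cite{PS}. Point~(i) follows from Lemma~\ref{necess} and Theorem~\ref{iso}.

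For~(ii), the function
\[
\beta\mapsto\log h_{1/\beta}(\Omega)=\min_{F\subseteq\Omega}\big(\log P(F)-\beta\log|F|\big)
\]
is concave, so it is differentiable outside a countable set. Where it is differentiable, its derivative equals $-\log|E|$ for every minimizer $E$. All minimizers then have the same volume, and~(i) applies.

Point~(iii) follows from Lemmas~\ref{necess} and~\ref{suff}.

A set $E$ as in~(iv) is not a ball, so $\mu\neq0$. By Lemma~\ref{suff} it is, up to translations, the only $\alpha$-Cheeger set for $\alpha=rP(E)/|E|<3/2$. By~\eqref{radius}, no other exponent is possible. If $F_1$ and $F_2$ are minimizers for exponents $\alpha_1<\alpha_2$, multiplying the two optimality inequalities gives $|F_2|\leq|F_1|$. So $\alpha\leq1$ would force $|E|$ to be at least the volume of the Cheeger set. Hence $\alpha>1$.
\end{proof}

\begin{rem}
Symmetry is used only to apply~\eqref{LM} to $C_\mu$ and $C_{s\mu}$, whose centroids are at the origin. Points~(iii) and~(iv) therefore hold for every convex $\Omega$, provided that~\eqref{LM} holds for all pairs of centered bodies. The centered logarithmic Brunn--Minkowski inequality is the subject of the recent preprint~\cite{LSX}, on which we do not rely.
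\end{rem}

\section{$\alpha$-Cheeger sets for boxes and waveguides\label{boxes}}

We conclude with the three-dimensional counterpart of the structure theorem for rectangles in~\cite{PS}. Let $\omega\subseteq\R^2$ be open, bounded and convex, with two axes of symmetry or with a center of symmetry. For $0<L\leq\infty$, let $Q_L=\omega\times(-L/2,L/2)$. Boxes correspond to a rectangular $\omega$. In $Q_\infty$ we also admit unbounded sets of finite volume.

\begin{thm}[Structure theorem of $\alpha$-Cheeger sets for waveguides]
For every $\alpha\in(1,3/2)$ there is a convex body $E_\infty$, of height $\bar L=\bar L(\alpha,\omega)$, such that the following hold:
\begin{itemize}
\item[(i)] if $L<\bar L$, then the $\alpha$-Cheeger set of $Q_L$ is convex, touches both bases, and is unique up to horizontal translations;
\item[(ii)] if $L=\bar L$, then the $\alpha$-Cheeger set of $Q_L$ is $E_\infty$, up to horizontal translations;
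\item[(iii)] if $\bar L<L\leq\infty$, then the $\alpha$-Cheeger sets of $Q_L$ are all the translates of $E_\infty$ contained in $\overline{Q_L}$; in particular, there are infinitely many.
\end{itemize}
\end{thm}
\begin{proof}
Let $1\leq L<\infty$, and let $E=C+B_r$ be an $\alpha$-Cheeger set of $Q_L$. Its ratio is at most $h_\alpha(Q_1)$. The divergence theorem, applied to the field $(x_1,x_2,0)$, gives $P(E)\geq c(\omega)|E|$. Together with the isoperimetric inequality, this bounds $|E|$ and $P(E)$ from above and from below, independently of $L$. The same is then true for $r$, by~\eqref{radius}. Since $P(E)\geq2rM(C)$, the diameter of $E$ is less than a constant $L_0\geq1$ independent of $L$.

Let $E_\infty$ be an $\alpha$-Cheeger set of $Q_{L_0}$, centered vertically. For $L_0\leq L<\infty$, each $\alpha$-Cheeger set of $Q_L$ has a translate in $Q_{L_0}$. By Theorem~\ref{cheeger}, it is therefore a translate of $E_\infty$. Since $P(F\cap Q_L)\leq P(F)$, we also have $h_\alpha(Q_\infty)=h_\alpha(Q_{L_0})$. An $\alpha$-Cheeger set of $Q_\infty$ is a $(\Lambda,r_0)$-minimizer, as in Lemma~\ref{reg}. Having finite volume, it is bounded by the density estimates, so it too is a translate of $E_\infty$. Points~(ii) and~(iii) follow.

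Now let $L<\bar L$, and let $E$ be an $\alpha$-Cheeger set of $Q_L$. If $E$ does not touch both bases, we can translate it so that it touches neither. All the directions with $h_E(u)=h_{Q_L}(u)$ are then horizontal. So $E$ is in equilibrium in $Q_{L_0}$, with the same radius~\eqref{radius}. By Lemma~\ref{suff}, $E$ is a translate of $E_\infty$, which is impossible because $L<\bar L$. Point~(i) now follows from Theorem~\ref{cheeger}.
\end{proof}

\begin{rem}
If $\omega$ is the unit disk, a cylinder of length $\ell$ capped by two half-balls is in equilibrium with $r=1/2$, the measure $\mu$ being uniform on the equator. Condition~\eqref{radius} gives
\[
\ell=\frac23\cdot\frac{3-2\alpha}{\alpha-1}\,,\qquad\bar L=\ell+2\,,
\]
to be compared with the length $\frac\pi2\cdot\frac{2-\alpha}{\alpha-1}$ found in~\cite{PS} for rectangles.

In a box, instead, $\mu$ is concentrated on the six normals to the faces. In a cube the six masses are equal by symmetry. Hence all the isoperimetric sets of a cube, including its Cheeger set, are homothetic to members of the single family $E_\mu$, with $\mu=t\sum_i(\delta_{e_i}+\delta_{-e_i})$ and $t\geq0$.
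\end{rem}

\end{document}
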